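\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\oJ}{\overline{\mathcal{J}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[Minimal periods in the plane]{Rabinowitz's Minimal Period Conjecture for Second Order Hamiltonian Systems in the Plane}
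\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Autonomous second order Hamiltonian systems; minimal period; brake orbits; curve shortening}
\subjclass[2020]{Primary 37J46; Secondary 34C25, 53E10, 58E05}

\begin{abstract}
We study minimal periods of solutions of $\ddot u=-\nabla V(u)$ in the plane. Suppose that $V$ is of class $C^2$, nonnegative, $o(|x|^2)$ at the origin, and satisfies the Ambrosetti--Rabinowitz condition at infinity. We prove that every $T>0$ is the minimal period of a solution. This confirms Rabinowitz's conjecture for second order systems with two degrees of freedom, with no convexity, symmetry or nondegeneracy assumption. The solution either runs along a Jordan curve or oscillates along an arc without self-intersections. We prove a similar theorem for asymptotically linear systems. The method is a minimax over Jordan curves for the action minus a small multiple of the enclosed area.
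\end{abstract}

\maketitle

\section{Introduction}

This article deals with the autonomous second order Hamiltonian system
\begin{equation}\label{sys}
\begin{cases}
\ddot u(t)=-\nabla V(u(t)),\\
u(0)=u(T),\\
\dot u(0)=\dot u(T),
\end{cases}
\end{equation}
where $V\in C^2(\bR^n,\bR)$. Variational methods and degree theory produce solutions of \eqref{sys}. As a rule they do not tell whether the solution found is an orbit of period $T/p$ run through $p$ times. In 1978 Rabinowitz \cite{RA1} proved that \eqref{sys} has a nonconstant solution for every $T>0$ if
\begin{equation}\label{rab}
\begin{gathered}
V\ge0,\qquad V(x)=o(|x|^2)\ \text{ as } x\to0,\\
0<\mu V(x)\le(\nabla V(x),x)\ \text{ for some $\mu>2$ and all large $|x|$.}
\end{gathered}
\end{equation}
He conjectured that under the same assumptions there is a solution whose minimal period is $T$.

Our aim is to prove this conjecture for $n=2$ (Theorem \ref{super}). The solution we find is \emph{simple}: it is either an embedded loop, or a brake orbit going back and forth along an arc without self-intersections. We also obtain simple solutions of prescribed minimal period for asymptotically linear systems (Theorem \ref{asym}), and for almost every admissible period when $V$ only has a quadratic lower bound (Theorem \ref{almost}).

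The first order version of the conjecture was proved for strictly convex Hamiltonians by Ekeland and Hofer \cite{EH}; see \cite{ZH} for partially convex reversible systems. For even potentials Long \cite{LO1} found a solution of minimal period $T$ or $T/3$, and Duan and Wu \cite{DW} have recently removed the second possibility. They also survey results that rely on monotonicity of $V$ along rays. Under \eqref{rab} alone, the best result known to us is Long's lower bound $T/(n+2)$ for the minimal period \cite{LO2}, later improved to $T/(n+1)$ \cite{LO3}. In the plane it leaves the three values $T$, $T/2$ and $T/3$.

For asymptotically linear systems, Fura and Rybicki \cite{FR} used the degree for $SO(2)$-equivariant gradient maps to find continua of periodic solutions bifurcating from infinity. They determined the possible minimal periods of the solutions close to infinity, and gave conditions under which the minimal period changes along the continuum. Their work was our starting point. Minimal periods for such systems are also studied, under other hypotheses, in \cite{KC,ZE}.

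We carry out the linking argument of Rabinowitz \cite{RA2} inside the set of Jordan curves. Working with embedded curves in order to avoid iterates is the idea of Lusternik and Schnirelmann. For closed geodesics it has been implemented with the curve shortening flow by Grayson \cite{GR} and Angenent \cite{AN3}. There are two obstacles in our setting. The Jacobi metric degenerates where the velocity vanishes, and the energy which defines it is unknown. Moreover, every iterate of a simple brake orbit is a limit of Jordan curves, so embeddedness alone does not rule out iterates.

To overcome the first obstacle we use a curve shortening flow that is almost frozen where the kinetic energy is small, together with the monotonicity trick of Struwe \cite{ST}. To overcome the second we subtract from the action $\lambda$ times the enclosed area. This pushes the curve outwards. We show that, for small $\lambda>0$, a stationary curve close to a brake orbit must turn left at every reversal of its motion. By the theorem of turning tangents there are then exactly two reversals, and the limit as $\lambda\to0$ is not an iterate. Functionals of the type ``length minus area'' on embedded curves have been used before to find magnetic orbits and curves of constant curvature, see \cite{AM,KL,SS}. The comparison of a reversal with a parabolic throw goes back to Seifert \cite{SE}.

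The proof is two-dimensional, and it does not settle the conjecture for general potentials when $n\ge3$. As in \cite{DW,LO1} we assume that $V$ is of class $C^2$, whereas the existence theorem of \cite{RA1} needs only $C^1$.

Section \ref{prelim} collects facts about planar loops, the Maupertuis--Jacobi principle and curve shortening. In Section \ref{abstract} we solve the perturbed problem (Theorem \ref{exist}) and show that limits of its solutions are simple (Theorem \ref{limit}). Section \ref{results} contains the main theorems, and Section \ref{examples} three examples.

\section{Preliminaries}\label{prelim}

From now on $n=2$. In this section and the next we assume that
\begin{enumerate}
\item[\textbf{(a1)}] $V\in C^2(\bR^2,\bR)$ and $V\ge V(0)=0$,
\item[\textbf{(a2)}] $V(x)\ge\frac12(Ax,x)-C_0$ for a positive definite symmetric matrix $A$ and a constant $C_0$.
\end{enumerate}
For a positive semidefinite matrix $A$ put $T(A)=2\pi/\sqrt{\max\spec A}\in(0,\infty]$, and put $T_0=T(\nabla^2V(0))$.

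Let $J$ be the rotation by $+\pi/2$, and let $C^1_T=C^1(\bR/T\bZ,\bR^2)$. For $u\in C^1_T$ and $\lambda\ge0$ define
\[
\cA(u)=\frac12\int_0^T(Ju,\dot u)\,dt,\qquad
\Phi_{T,\lambda}(u)=\int_0^T\Big(\frac12|\dot u|^2-V(u)\Big)dt-\lambda\cA(u).
\]
Thus $\cA$ is the signed area. Constant loops have $\Phi_{T,\lambda}\le0$. If $u$ is of class $W^{2,2}$ near the support of $\xi$, then
\begin{equation}\label{firstvar}
\Phi_{T,\lambda}'(u)\xi=\int_0^T(-\ddot u-\nabla V(u)+\lambda J\dot u,\xi)\,dt.
\end{equation}
We say that $u$ has \emph{energy} $E$ if $\frac12|\dot u|^2+V(u)\equiv E$.

\begin{Definition}
A solution $u$ of \eqref{sys} is \emph{simple} if either $u:\bR/T\bZ\to\bR^2$ is an embedding, or, after a shift of time, $u$ is even and injective on $[0,T/2]$.
\end{Definition}

A simple solution has minimal period $T$. Let $\cJ_T\subset C^1_T$ be the open set of counterclockwise embeddings, and $\oJ_T$ its closure in $C^1_T$. The following properties pass from $\cJ_T$ to every $u\in\oJ_T$:
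\begin{enumerate}
\item[(J1)] the winding number of $u$ about any point off its image is $0$ or $1$,
\item[(J2)] $u$ has no transversal self-intersection,
\item[(J3)] if $\dot u$ has no zeros, then its argument increases by $2\pi$ over $[0,T]$.
\end{enumerate}

By a \emph{frame} we mean a positively oriented Cartesian coordinate system $(x_1,x_2)$. The components of a loop $u$ in a frame are written $u^1,u^2$.

\begin{Definition}
A rectangle $B=[a_-,a_+]\times[b_-,b_+]$ in some frame is a \emph{box} for $u\in C^1_T$ if $u$ meets $B$, $u$ misses the two horizontal sides of $B$, and $\dot u^1(t)\ne0$ whenever $u(t)\in B$. The box is \emph{outer} if $u$ has winding number $0$ about the points of its upper side.
\end{Definition}

If $B$ is a box, then $u^{-1}(B)$ consists of finitely many intervals. We call the restrictions of $u$ to them the \emph{strands}. The $i$-th strand runs along the graph of a function $f_i\in C^1[a_-,a_+]$, and it has a sign $\sigma_i=\sign\dot u^1$.

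\begin{Lemma}\label{box}
\begin{enumerate}
\item[(i)] A box for $u$ is a box for all $v$ near $u$ in $C^1_T$, and the strands of $v$ converge in $C^1$ to those of $u$ as $v\to u$.
\item[(ii)] If $x$ lies on $u$ and $\dot u\neq0$ on $u^{-1}(x)$, then $x$ is an interior point of a box.
\item[(iii)] If $u\in\oJ_T$, the strands in a box can be numbered so that $f_1\le\dots\le f_m$ and the signs $\sigma_i$ alternate, with $\sigma_m=-1$ if and only if the box is outer.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) holds because the strands cross the vertical sides transversally. In (ii) the set $u^{-1}(x)$ is finite. Choose a frame in which none of the corresponding velocities is vertical, and take a small rectangle centred at $x$ which is much higher than wide.

If $u\in\cJ_T$, the strands are disjoint, and crossing the $i$-th strand upwards changes the winding number by $\sigma_i$. So (iii) follows from (J1). For $u\in\oJ_T$ we pass to the limit using (i).
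\end{proof}

For a given $u\in\oJ_T$ we number the strands in all boxes by means of one fixed approximating sequence from $\cJ_T$, so that the numberings are compatible.

Suppose that $u$ has energy $E$ and that, on a strand with graph $f$ and sign $\sigma$, it is a $W^{2,2}$ solution of
\begin{equation}\label{mag}
\ddot u+\nabla V(u)=\lambda\beta(t)J\dot u .
\end{equation}
Since $f''\,(\dot u^1)^2=\ddot u^2-f'\ddot u^1$ and $(1+f'^2)(\dot u^1)^2=2(E-V)$, we have almost everywhere
\begin{equation}\label{graph}
f''=F(x_1,f,f')+\lambda\sigma\beta\,\frac{(1+f'^2)^{3/2}}{\sqrt{2(E-V)}},\qquad
F(x,q)=\frac{(1+q^2)(q\,\partial_1V-\partial_2V)}{2(E-V)} .
\end{equation}

We turn to the Maupertuis--Jacobi principle. Let $\cE$ be the space of smooth counterclockwise embeddings $\gamma:\bR/2\pi\bZ\to\bR^2$ with the $C^\infty$ topology. We write $l$ for arclength, $\bt$ for the unit tangent, $N=J\bt$ for the inner normal and $k$ for the curvature. For $E\ge\max_\gamma V$ put
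\[
w_E=\sqrt{2(E-V)},\qquad S_E(\gamma)=\int_\gamma w_E\,dl .
\]
The integral $\int_\gamma w_E^{-1}dl$ decreases strictly in $E$ and tends to $0$ as $E\to\infty$. It tends to $\infty$ as $E\downarrow\max_\gamma V$, because $V\circ\gamma$ is of class $C^2$. So it equals $T$ for exactly one value $E=E_T(\gamma)>\max_\gamma V$. Let $u_\gamma\in\cJ_T$ be the parametrization of $\gamma$ which starts at $\gamma(0)$ and has energy $E_T(\gamma)$, and put
\[
I_{T,\lambda}(\gamma)=\Phi_{T,\lambda}(u_\gamma)=S_{E_T(\gamma)}(\gamma)-TE_T(\gamma)-\lambda\cA(\gamma).
\]
By strict monotonicity $E_T(\gamma)$ depends continuously on $\gamma$, and hence so do $u_\gamma$ and $I_{T,\lambda}(\gamma)$.

\begin{Lemma}\label{jacobi}
Let $\gamma\in\cE$ and $E_*=E_T(\gamma)$.
\begin{enumerate}
\item[(i)] $I_{T,\lambda}(\gamma)\le\Phi_{T,\lambda}(v)$ for every $v\in\cJ_T$ with the same image as $\gamma$.
\item[(ii)] If $E\ge\max_\gamma V$, then
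\[
S_E(\gamma)-TE-\lambda\cA(\gamma)\le I_{T,\lambda}(\gamma)-\frac{T(E-E_*)^2}{4\max(E,E_*)} .
\]
\item[(iii)] $I_{T',\lambda}(\gamma)\ge I_{T,\lambda}(\gamma)+(T-T')E_*$ for every $T'>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i) integrate $w_{E_*}(v)|\dot v|\le\frac12|\dot v|^2+E_*-V(v)$. For (ii) note that
\[
S_E-S_{E_*}-T(E-E_*)=-\int_\gamma\frac{(w_E-w_{E_*})^2}{2w_{E_*}}\,dl,\qquad
w_E-w_{E_*}=\frac{2(E-E_*)}{w_E+w_{E_*}} .
\]
Part (iii) is (ii) for the period $T'$ with $E=E_*$.
\end{proof}

We shall use the flow
\begin{equation}\label{flow}
\partial_s\gamma_s=M(\gamma_s)\,kN,
\end{equation}
where $M\in C^\infty(\bR^2)$ is positive and constant outside a compact set. The normal velocity $M(x)k$ is smooth, uniformly parabolic and linear in $k$, and the equation does not depend on the orientation of the curve. So the following is a special case of the results of Angenent and Oaks.

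\begin{Theorem}[\cite{AN1,AN2,OA}]\label{oaks}
For every $\gamma_0\in\cE$, equation \eqref{flow} has a unique maximal smooth solution $\gamma_s\in\cE$, $0\le s<s_*$. If $s_*<\infty$, then $\gamma_s$ shrinks to a point as $s\to s_*$.
\end{Theorem}

By standard parabolic theory, the solution on a compact subinterval of $[0,s_*)$ persists under small changes of $(\gamma_0,M)$ and depends continuously on them in the $C^\infty$ topology.

Put $v=Mk$. Then $\partial_s\,dl=-kv\,dl$ and $\partial_s(k\,dl)=v_{ll}\,dl$. For a $C^1$ function $\phi$ on the plane it follows that
\begin{equation}\label{evol}
\frac d{ds}\int_{\gamma_s}\phi\,dl=\int_{\gamma_s}M\big(k\,\partial_N\phi-\phi k^2\big)dl,\qquad
\frac d{ds}\cA(\gamma_s)=-\int_{\gamma_s}Mk\,dl .
\end{equation}
If $\phi\ge0$ is smooth, then $\int_{\gamma_s}\phi|k|\,dl$ is locally Lipschitz in $s$. Kato's inequality $(\sign v)v_{ll}\le|v|_{ll}$ and the formula $\phi_{ll}=(\nabla^2\phi\,\bt,\bt)+k\,\partial_N\phi$ give, for almost every $s$,
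\begin{equation}\label{kato}
\frac d{ds}\int_{\gamma_s}\phi|k|\,dl\le\int_{\gamma_s}M\big(|\nabla^2\phi|\,|k|+2|\nabla\phi|\,k^2\big)dl .
\end{equation}
Finally, for every smooth vector field $Y$,
\begin{equation}\label{div}
\int_\gamma(DY\,\bt,\bt)\,dl=-\int_\gamma(Y,kN)\,dl .
\end{equation}
By \eqref{kato} with $\phi=1$ the total curvature $\int|k|\,dl$ does not increase. By \eqref{div} with $Y(x)=x-x_0$, a curve which shrinks to a point $x_0$ under \eqref{flow} therefore has length tending to $0$.

\section{Abstract results}\label{abstract}

Fix an interval $[T_-,T_+]\subset(T(A),T_0)$. We first set up the minimax problem. Let $e$ be a unit eigenvector of $A$ for its largest eigenvalue. Choose $\zeta>0$ with $(1+\zeta^2)T_-^{-2}<T(A)^{-2}$, and consider the ellipses
\[
h_0(a,r)(\vartheta)=a+r(\cos\vartheta\;e+\zeta\sin\vartheta\;Je),\qquad a\in\bR^2,\ r>0 .
\]
Given $0<r_0<R$, let $Q=\{|a|\le R\}\times[r_0,R]$ and
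\[
\Gamma=\{h\in C(Q,\cE):h=h_0\text{ on }\partial Q\},\qquad
c_\lambda(T)=\inf_{h\in\Gamma}\max_Q I_{T,\lambda}\circ h .
\]

\begin{Lemma}\label{link}
There are $r_0$, $R$, $\alpha>0$ and $\lambda_0\in(0,1]$ such that, for all $T\in[T_-,T_+]$ and $\lambda\in[0,\lambda_0]$,
\[
\max_{\partial Q}I_{T,\lambda}\circ h_0\le\alpha/2,\qquad \alpha\le c_\lambda(T)\le C_0T_+ .
\]
The function $c_\lambda$ is nonincreasing.
\end{Lemma}

\begin{proof}
Let $\Pi(u)=(\bar u,\|\dot u\|_{L^2})\in\bR^3$, where $\bar u$ is the mean value of $u$. Since $T_+<T_0$, there is $\omega<2\pi/T_+$ with $V(x)\le\frac12\omega^2|x|^2$ near $0$. If $\Pi(u)=(0,\rho)$ and $\rho>0$ is small, then $u$ is uniformly small, and Wirtinger's inequality gives
\[
\Phi_{T,\lambda}(u)\ge\frac{\rho^2}2\Big(1-\frac{\omega^2T^2}{4\pi^2}-\frac{\lambda T}{2\pi}\Big).
\]
Fix such a $\rho$. For suitable $\lambda_0$ and $\alpha>0$ we obtain
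\begin{equation}\label{sphere}
\Pi(u)=(0,\rho)\ \Longrightarrow\ \Phi_{T,\lambda}(u)\ge\alpha .
\end{equation}

Put $v_{a,r}(t)=h_0(a,r)(2\pi t/T)$. By (a1), $\Phi_{T,\lambda}(v_{a,r})\le\pi^2r^2(1+\zeta^2)/T$. By (a2),
\[
\Phi_{T,\lambda}(v_{a,r})\le C_0T-\frac T2(Aa,a)-\pi^2Tr^2\big(T(A)^{-2}-(1+\zeta^2)T^{-2}\big).
\]
So we can choose $r_0$ and $R$ such that $\Phi_{T,\lambda}(v_z)\le\alpha/2$ for $z\in\partial Q$, and $\|\dot v_{a,r_0}\|_{L^2}<\rho<\|\dot v_{a,R}\|_{L^2}$. Lemma \ref{jacobi}(i) gives both upper bounds.

The map $z\mapsto\Pi(v_z)$ has degree $1$ on $Q$ at the point $(0,\rho)$. A parametrization of $\gamma\in\cE$ starting at $\gamma(0)$ is described by a density $\varrho=dt/d\vartheta>0$ with integral $T$. Its action
\[
\int_0^{2\pi}\Big(\frac{|\gamma'|^2}{2\varrho}-V(\gamma)\varrho\Big)d\vartheta-\lambda\cA(\gamma)
\]
is convex in $\varrho$. For $z\in\partial Q$, linear interpolation of densities therefore joins $v_z$ to $u_{h_0(z)}$ inside $\{\Phi_{T,\lambda}\le\alpha/2\}$. By \eqref{sphere}, for every $h\in\Gamma$ the map $z\mapsto\Pi(u_{h(z)})$ also has degree $1$ at $(0,\rho)$. Hence $c_\lambda(T)\ge\alpha$. Monotonicity follows from Lemma \ref{jacobi}(iii).
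\end{proof}

The minimax curve may touch itself, and then it does not solve the Euler--Lagrange equation of $\Phi_{T,\lambda}$. The next definition describes what it does satisfy.

\begin{Definition}
Let $\lambda>0$. A nonconstant loop $u\in\oJ_T$ of class $W^{2,\infty}$ is a \emph{$\lambda$-orbit} of period $T$ if there is a measurable function $\beta:\bR/T\bZ\to\{0,1\}$ such that
\begin{enumerate}
\item[\textbf{(o1)}] equation \eqref{mag} holds almost everywhere,
\item[\textbf{(o2)}] in every outer box, $\beta=1$ almost everywhere on the highest strand, and $f_{m-1}<f_m$ almost everywhere if $m\ge2$.
\end{enumerate}
\end{Definition}

By (o1), a $\lambda$-orbit has constant energy. We first show that the families in $\Gamma$ can be made compact near their top level. In the next lemma and theorem we fix $\lambda\in(0,\lambda_0]$ and a point $T\in(T_-,T_+)$ at which $c_\lambda$ is differentiable. We write
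\[
c=c_\lambda(T),\qquad K=|c_\lambda'(T)|+2,\qquad I=I_{T,\lambda},\qquad \Phi=\Phi_{T,\lambda}.
\]

\begin{Lemma}\label{compact}
For all small $\ve>0$ there are $h_\ve\in\Gamma$ with $\max I\circ h_\ve\le c+(K+1)\ve$ which have the following property. If $\ve_j\to0$ and $I(h_{\ve_j}(z_j))>c-\ve_j$, then a subsequence of the loops $u_{h_{\ve_j}(z_j)}$ converges in $C^1_T$. Every such limit has constant energy $E\le K+3$, and in each of its boxes the functions $f_i$ are of class $W^{2,2}$.
\end{Lemma}

\begin{proof}
For small $\ve$ there is $h\in\Gamma$ with $\max I_{T-\ve,\lambda}\circ h\le c+K\ve$. By Lemma \ref{jacobi}(iii),
\[
I(h(z))+\ve E_T(h(z))\le c+K\ve\qquad\text{for all }z\in Q .
\]
Thus $I\circ h\le c+K\ve$, and $E_T\circ h\le K+3$ on the compact set $Z=\{I\circ h\ge c-3\ve\}$. For small $\ve$ this set misses $\partial Q$.

Put $\delta=\ve^{1/3}$, $\eta=\ve/(4T)$ and $D=\{V\le K+4\}$. Choose $r>0$ with the following two properties. For $z\in Z$, every open disc of radius $r$ tangent to the curve $h(z)$ is disjoint from that curve. Moreover, $|V(x)-V(y)|\le\eta$ whenever $x\in D$ and $|x-y|\le3r$. Then choose $M_0>0$ with
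\[
M_0\le\eta^{3/2},\qquad 2M_0\ve<r^2 .
\]
Let $\widetilde V$ be smooth with $V\le\widetilde V\le V+\delta$. Let $\psi(y)=y^2e^{-1/y}$ for $y>0$ and $\psi(y)=0$ for $y\le0$.

For $z\in Z$ let $\gamma_s$ be the solution of \eqref{flow} with
\[
\gamma_0=h(z),\qquad M=M_0+\psi\big(E_T(\gamma_0)-2\delta-\widetilde V\big).
\]
Write $E_s=E_T(\gamma_s)$ and $I_s=I(\gamma_s)$. Call a time $s\le\ve$ \emph{admissible} if $s<s_*$ and $|E_{s'}-E_0|\le\delta$ for all $s'\le s$. At admissible times $\gamma_s$ lies in $D$ and has length at most $T\sqrt{2(K+4)}$. In Steps 1--3 all constants depend only on $V$, $K$ and $T$.

\step{Step 1. If $s$ and $s'$ are admissible, then $\max_{\gamma_s}V\le E_{s'}+\eta$.}

Suppose that $x$ lies on $\gamma_s$ and $V(x)>E_{s'}+\eta$. On the disc $B_{3r}(x)$ we then have $V>E_{s'}\ge E_0-\delta$. So $M=M_0$ on this disc, and $\gamma_{s'}$ does not meet it.

Suppose that a disc $B_r(y)\subset B_{3r}(x)$ misses $\gamma_0$. By comparison with the circle about $y$ whose squared radius decreases from $r^2$ at the rate $2M_0$, the flow does not reach $y$ by the time $\ve$. Taking $y=x$, we see that $\gamma_0$ has a point in $B_r(x)$. The centres of the two discs of radius $r$ tangent to $\gamma_0$ at that point are never reached. They are separated by $\gamma_0$, hence also by $\gamma_{s'}$. This is impossible, since both lie in $B_{3r}(x)$.

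\step{Step 2. The action along the flow.}

Let $s_1\le s_2$ be admissible, and put $E=E_{s_2}+2\eta$ and $w=w_E$. On the curves $\gamma_s$ with $s\le s_2$ we have $w^2\ge2\eta$ by Step 1, and $w^2\ge2(E_0-\delta-V)$. Therefore, on these curves,
\[
M\le\eta^{3/2}+w^4\le Cw^3,\qquad |\partial_Nw+\lambda|\le C/w,
\]
\[
wM\ge G:=(E_0-3\delta-V)_+^{1/2}\,\psi(E_0-3\delta-V).
\]
By \eqref{evol} and Young's inequality,
\begin{align*}
\frac d{ds}\big(S_E-\lambda\cA\big)(\gamma_s)
&=\int_{\gamma_s}\big(Mk(\partial_Nw+\lambda)-wMk^2\big)dl\\
&\le\int_{\gamma_s}\Big(\frac{CM}{w^3}-\frac12wMk^2\Big)dl
\le C_1-\frac12\int_{\gamma_s}Gk^2\,dl,
\end{align*}
with $C_1\ge1$. We integrate this from $s_1$ to $s_2$. At $s_2$ we use
\[
I_{s_2}\le(S_E-\lambda\cA)(\gamma_{s_2})-TE+2T\eta,
\]
and at $s_1$ we use Lemma \ref{jacobi}(ii). Put $\theta=1/(2C_1)$. If $s_2\le\theta\ve$, we obtain, with a constant $c_1>0$,
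\begin{equation}\label{main}
I_{s_2}+c_1(E_{s_2}+2\eta-E_{s_1})^2+\frac12\int_{s_1}^{s_2}\!\!\int_{\gamma_s}Gk^2\,dl\,ds\le I_{s_1}+\ve .
\end{equation}

\step{Step 3. Stopping the flow.}

Put $L=2(K+2)$ and
\[
H(z,s)=\frac s{\theta\ve}+\frac1{L\ve}\max_{0\le s'\le s}(I_0-I_{s'}),\qquad 0\le s<s_* .
\]
This function is continuous, and strictly increasing in $s$. As long as $H\le1$ we have $s\le\theta\ve$ and $I_s\ge I_0-L\ve\ge\alpha/2$.

All such times are admissible. Indeed, at a first time with $|E_s-E_0|=\delta$, inequality \eqref{main} would give $c_1(\delta-2\eta)^2\le(L+1)\ve$, which is false for small $\ve$. Since $I_s$ is at most $\sqrt{2(K+4)}$ times the length of $\gamma_s$, the length stays away from $0$ as long as $H\le1$. By Theorem \ref{oaks} and the remark after \eqref{div}, $H$ exceeds $1$ before the time $s_*$.

Let $\chi:Q\to[0,1]$ be continuous, with $\chi=1$ where $I\circ h\ge c-2\ve$ and $\chi=0$ where $I\circ h\le c-3\ve$. The equation $H(z,s(z))=\chi(z)$ defines a continuous function $s(z)$ on $Z$. Put $h_\ve(z)=\gamma_{s(z)}$ for $z\in Z$, and $h_\ve(z)=h(z)$ otherwise. Then $h_\ve\in\Gamma$, and $I\circ h_\ve\le c+(K+1)\ve$ by \eqref{main}.

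Suppose that $I(h_\ve(z))>c-\ve$. Then $z\in Z$, and \eqref{main} gives $I_{s'}>c-2\ve$ for all $s'\le s(z)$. Hence $\chi(z)=1$, and the second term of $H(z,s(z))$ is less than $1/2$. Using \eqref{main} once more, we get
\begin{equation}\label{diss}
\frac{\theta\ve}2\le s(z)\le\theta\ve,\qquad \int_0^{s(z)}\!\!\int_{\gamma_s}Gk^2\,dl\,ds\le L\ve .
\end{equation}

\step{Step 4. Compactness.}

Let $\ve_j$ and $z_j$ be as in the statement. Let $\gamma^j_s$, $0\le s\le s_j$, be the corresponding flows. Put $\gamma^j=\gamma^j_{s_j}$ and $u_j=u_{\gamma^j}$. After passing to a subsequence, $E_T(\gamma^j)$ and $E_T(\gamma^j_0)$ tend to the same number $E\le K+3$, and $u_j\to u$ uniformly. The speeds $|\dot u_j|$ converge uniformly to $w_E(u)$.

Let $\Sigma\subset\{V<E\}$ be compact. For large $j$ the weights $G$ have a common positive lower bound on $\Sigma$. By \eqref{diss} there are times $s_j'\le s_j$ at which the integral of $k^2$ over the part of the curve in $\Sigma$ is bounded independently of $j$. Let $\phi\ge0$ be smooth and supported in $\Sigma$. Between the times $s_j'$ and $s_j$, the integral $\int\phi|k|\,dl$ increases by at most $O(\ve_j)$, and $\int\phi^2dl$ changes by $O(\ve_j)$. This follows from \eqref{evol}, \eqref{kato} and \eqref{diss}. The Cauchy--Schwarz inequality at the time $s_j'$ now gives
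\begin{equation}\label{curv}
\limsup_j\int_{\gamma^j}\phi|k|\,dl\le C_\Sigma\limsup_j\Big(\int_{\gamma^j}\phi^2\,dl\Big)^{1/2},
\end{equation}
where $C_\Sigma$ does not depend on $\phi$.

Let $V(y)<E$, and fix such a $\phi$ equal to $1$ near $y$. For small $\rho$ let $\chi_\rho$ be a smooth nondecreasing function with $\chi_\rho'=1$ on $[-\rho,\rho]$ and $|\chi_\rho|\le2\rho$. Apply \eqref{div} to
\[
Y(x)=\phi(x)\big(\chi_\rho(x_1-y_1),\chi_\rho(x_2-y_2)\big).
\]
We find that the length of $\gamma^j$ in $B_\rho(y)$ is at most $3\rho\int_{\gamma^j}(|\nabla\phi|+\phi|k|)\,dl\le C\rho$. Inequality \eqref{curv}, for a cut-off function supported in $B_{2\rho}(y)$, then gives
\[
\limsup_j\int_{\gamma^j\cap B_\rho(y)}|k|\,dl\le C\sqrt\rho .
\]
So the directions of $\dot u_j$ are equicontinuous at every $t$ with $V(u(t))<E$. At the other times the limit speed vanishes. As the speeds converge uniformly, the sequence $(\dot u_j)$ is equicontinuous everywhere. Hence $u_j\to u$ in $C^1_T$, and $u$ has energy $E$.

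Finally let $B$ be a box for $u$. Fix a smooth cut-off function which equals $1$ near the strands and is supported in $\{V<E\}\cap\{b_-<x_2<b_+\}$. Apply \eqref{curv} to its product with $\varphi(x_1)$, where $0\le\varphi\in C_c^\infty(a_-,a_+)$. On a graph we have $|k|\,dl=|(\arctan f')'|\,dx_1$, so
\[
\Big|\int\varphi'\arctan f_i'\,dx_1\Big|\le C\|\varphi\|_{L^2}.
\]
This extends to nonnegative Lipschitz $\varphi$ by mollification, and then to $\varphi$ of any sign. Hence $f_i\in W^{2,2}(a_-,a_+)$.
\end{proof}

\begin{Theorem}\label{exist}
Let $\lambda\in(0,\lambda_0]$, and let $c_\lambda$ be differentiable at $T\in(T_-,T_+)$. Then there is a $\lambda$-orbit $u$ of period $T$ with $\Phi_{T,\lambda}(u)=c_\lambda(T)$ and energy at most $|c_\lambda'(T)|+5$.
\end{Theorem}

\begin{proof}
Let $\cC\subset\oJ_T$ be the set of all limits described in Lemma \ref{compact}. It is nonempty and compact, and $\Phi=c>0$ on it. In particular its elements are nonconstant. For small $\ve$, all loops $u_{h_\ve(z)}$ with $I(h_\ve(z))>c-\ve$ lie in any given neighbourhood of $\cC$.

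\step{Step 1. Two kinds of moves.}

Let $u\in\cC$. For $v\in\cJ_T$ near $u$ we consider the following variations $\xi(v)$.
\begin{enumerate}
\item[(m1)] $\xi(v)=Y\circ v$, where $Y\in C_c^\infty(\bR^2,\bR^2)$.
\item[(m2)] $\xi(v)=(0,\varphi(v^1))$ on the highest strand of $v$ in $B$, and $\xi(v)=0$ at all other times. Here $B$ is a box for $u$ and $0\le\varphi\in C_c^\infty(a_-,a_+)$.
\end{enumerate}
In both cases $\xi(v)$ is bounded in $C^1_T$. Moreover $v+\tau\xi(v)\in\cJ_T$ for $0\le\tau\le\tau_0$, with $\tau_0>0$ independent of $v$. The move $v\mapsto v+\tau\xi(v)$ commutes with reparametrization, and it acts continuously on the corresponding curves in $\cE$.

The number $\Phi'(v)\xi(v)$ has a limit as $v\to u$ in $\cJ_T$. We call it the \emph{slope} of the move. For (m1) its existence is clear. For (m2), the highest strand of $v$ can accumulate only at strands of $u$ with graph $f_m$ and sign $\sigma_m$, by Lemma \ref{box}. Since $u$ has constant energy, such strands differ only by a shift of time. So the slope exists and can be computed on the $m$-th strand of $u$.

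\step{Step 2. At some $u\in\cC$ all slopes are nonnegative.}

This is a tightening argument of the kind used in \cite{PI}. Suppose that the claim fails. Then $\cC$ is covered by finitely many open balls $U_i\subset C^1_T$, with moves $\xi_i$ and constants $c_2,\tau_0>0$, such that
\[
v+\tau\xi_i(v)\in\cJ_T,\qquad \Phi(v+\tau\xi_i(v))\le\Phi(v)-c_2\tau
\]
for $v\in\cJ_T\cap3U_i$ and $0\le\tau\le\tau_0$. Here $3U_i$ is the concentric ball of triple radius.

Choose continuous functions $\chi_i:Q\to[0,1]$ as follows. They equal $1$ if $u_{h_\ve(z)}\in U_i$ and $I(h_\ve(z))\ge c-\ve/2$. They vanish if $u_{h_\ve(z)}\notin2U_i$ or $I(h_\ve(z))\le c-\ve$. Apply the moves one after another to $h_\ve(z)$, with $\tau=\sqrt\ve\,\chi_i(z)$.

The total displacement is $O(\sqrt\ve)$. So for small $\ve$ the $i$-th move is applied only to loops in $3U_i$, and we obtain a family $\tilde h\in\Gamma$. By Lemma \ref{jacobi}(i),
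\[
I\circ\tilde h\le I\circ h_\ve-c_2\sqrt\ve\,\textstyle\sum_i\chi_i .
\]
Where $I\circ h_\ve\ge c-\ve/2$, some $\chi_i$ equals $1$, and the right side is at most $c+(K+1)\ve-c_2\sqrt\ve$. Thus $\max I\circ\tilde h<c$ for small $\ve$, a contradiction.

\step{Step 3. The equation where the velocity is nonzero.}

Let $u$ be given by Step 2, let $E$ be its energy, and put $\Omega=\{\dot u\ne0\}=\{V(u)<E\}$. Every point of $u(\Omega)$ is interior to a box, so $u\in W^{2,2}_{loc}(\Omega)$ by Lemma \ref{compact}. Differentiating the energy, we see that $\ddot u+\nabla V(u)$ is orthogonal to $\dot u$. So \eqref{mag} holds on $\Omega$ with some $\beta\in L^2_{loc}(\Omega)$.

In a box, let $\beta_i(x_1)$ be the value of $\beta$ on the $i$-th strand. By \eqref{firstvar}, the derivative of $\Phi$ in the direction $(0,\varphi(u^1))$ on this strand is $\lambda\int\sigma_i(1-\beta_i)\varphi\,dx_1$. We use (m1) with $\pm Y$, where $Y$ is supported in the box and equals $(0,\varphi(x_1))$ on the strands. We also use (m2), in the given frame and in the frame turned by $\pi$. This gives, almost everywhere,
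\begin{equation}\label{kkt}
\sum_{i=1}^m(\sigma_i-\sigma_i\beta_i)=0,\qquad \sigma_m\ge\sigma_m\beta_m,\qquad \sigma_1\le\sigma_1\beta_1 .
\end{equation}

At a given $x_1\in(a_-,a_+)$ consider a maximal group $f_p=\dots=f_q$ of strands through one point. A small rectangle with rational corners around this point is a box containing just these strands. There are countably many such rectangles. So for almost every $x_1$ the relations \eqref{kkt} hold for each maximal group, with $p,q$ in place of $1,m$.

For almost every $x_1$, the first and second derivatives of the functions in a group agree as well. By \eqref{graph} the numbers $\sigma_i\beta_i$, $p\le i\le q$, then have a common value $\bar\sigma$. By \eqref{kkt}, $\bar\sigma$ is the mean of $\sigma_p,\dots,\sigma_q$, and $\sigma_p\le\bar\sigma\le\sigma_q$. There are two cases.
\begin{itemize}
\item If $p=q$, then $\beta_p=1$.
\item If $p<q$, then $|\bar\sigma|<1$, because the signs alternate. Hence $\sigma_p=-1$ and $\sigma_q=1$. The group has even size, so $\bar\sigma=0$ and $\beta_p=\dots=\beta_q=0$.
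\end{itemize}
Thus $\beta\in\{0,1\}$ almost everywhere on $\Omega$. In an outer box $\sigma_m=-1$, so for almost every $x_1$ the highest group is a single strand. This is (o2).

\step{Step 4. The zeros of the velocity.}

By Step 3, $\ddot u$ is bounded on $\Omega$. As $\dot u$ is continuous and vanishes off $\Omega$, it is Lipschitz, and $\ddot u=0$ almost everywhere off $\Omega$. By (m1) and \eqref{firstvar},
\[
\int_{\Omega^c}(\nabla V(u),Y(u))\,dt=\lambda\int_\Omega(1-\beta)(J\dot u,Y(u))\,dt .
\]
Let $Y$ converge boundedly and pointwise to the field which equals $\nabla V$ on $\{V=E\}$ and $0$ elsewhere. We get $\nabla V(u)=0$ almost everywhere off $\Omega$. So (o1) holds, with $\beta=0$ off $\Omega$.
\end{proof}

The next theorem excludes iterates. It is here that the area term is needed.

\begin{Theorem}\label{limit}
Let $u_j$ be $\lambda_j$-orbits of periods $T_j\to T>0$, where $0<\lambda_j\to0$. Suppose that $u_j\to u$ in $C^1_{loc}(\bR,\bR^2)$ and that $u$ is nonconstant. Then $u$ is a simple solution of \eqref{sys}.
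\end{Theorem}

\begin{proof}
Clearly $u$ solves \eqref{sys} and belongs to $\oJ_T$. Let $\tau=T/p$ be its minimal period, and let $E_j$ be the energy of $u_j$.

\step{Step 1. Reduction to brake orbits.}

If $u(t)=u(t')$, then $\dot u(t')=\pm\dot u(t)$, by (J2) and conservation of energy. With the plus sign, $t'-t\in\tau\bZ$. With the minus sign, $u(t+s)=u(t'-s)$ for all $s$, and $\dot u$ vanishes at $(t+t')/2$. So if $\dot u$ has no zeros, then $u$ runs $p$ times along an embedded loop, and (J1) gives $p=1$.

We may therefore assume that $\dot u(0)=0$. Then $u$ is even, and $u(t)=u(t')$ implies $t'\equiv\pm t$ modulo $\tau$. Thus $u$ is injective on $[0,\tau/2]$, and it remains to show that $p=1$. The zeros of $\dot u$ are the times $t_i=i\tau/2$, and $\nabla V(u(t_i))\ne0$ because $u$ is nonconstant. Being even, $u$ has winding number $0$ about every point off its image.

Fix a small $\delta>0$ and put $\Delta_i=[t_i-\delta,t_i+\delta]$, $i=1,\dots,2p$. For large $j$ we have
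\[
\frac{d^2}{dt^2}V(u_j)=-|\nabla V(u_j)|^2+O(|\dot u_j|)<0\quad\text{on }\Delta_i .
\]
So $V(u_j)$ has exactly one critical point $t_{i,j}$ in $\Delta_i$, and $t_{i,j}\to t_i$. Modulo $T_j$, every zero of $\dot u_j$ is one of the $t_{i,j}$.

Fix $i$. We use the frame with origin $o_j=u_j(t_{i,j})$ in which $\nabla V(o_j)=(0,g_j)$ with $g_j>0$. The numbers $g_j$ have a positive limit, and
\[
\dot u_j(t_{i,j})=(\nu_j,0),\qquad \nu_j\to0 .
\]
For a small fixed $\rho>0$ we have $\partial_2V\ge g_j/2$ on $B_\rho(o_j)$. So the point $(0,\rho)$ stays away from the image of $u$, and for large $j$ the loop $u_j$ has winding number $0$ about it. Since $V\le E_j$ on $u_j$, it follows that
\begin{equation}\label{outside}
\begin{gathered}
\text{$u_j$ has winding number $0$ about $(0,x_2)$}\\
\text{whenever $0<x_2\le\rho$ and $V(0,x_2)>E_j$.}
\end{gathered}
\end{equation}
In the next two steps we show that $\nu_j<0$ for large $j$.

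\step{Step 2. $\nu_j\ne0$.}

Fix a large $j$ and suppose that $\nu_j=0$. The constants in this step may depend on $j$. We have $V(o_j)=E_j$, so $\dot u_j(t_*)=0$ at every time $t_*$ with $u_j(t_*)=o_j$. At the time $t_*+s$, equation \eqref{mag} gives first $\dot u_j^2=-g_js+O(s^2)$, and then $\ddot u_j^1=\lambda_jg_j\beta s+O(s^2)$. Hence
\begin{equation}\label{cusp}
\begin{aligned}
u_j^1(t_*+s)&=\lambda_jg_j\int_0^s(s-s')\,s'\,\beta(t_*+s')\,ds'+O(s^4),\\
u_j^2(t_*+s)&=-\tfrac12g_js^2+O(|s|^3).
\end{aligned}
\end{equation}
In particular there are finitely many such $t_*$ in a period. Each of them gives an ascending leg ($s<0$) and a descending leg ($s>0$). In a small square $[-r,r]^2$ the curve consists of these legs, and they are graphs over the $x_2$-axis with $|x_1|\le C|x_2|^{3/2}$.

Turn the frame so that the old $x_1$-axis points upwards. For $0<r'<r$ the rectangle $\{|x_1|\le r,\ -r\le x_2\le-r'\}$ is then a box. It is outer by \eqref{outside}, because its side $x_1=r$ is joined to $(0,r)$ along the boundary of the square without meeting the curve. Its highest strand is the one with the largest $x_1$. By Lemma \ref{box}(iii) this strand belongs to an ascending leg. By (o2) this leg is the same for all $r'$, and $\beta=1$ almost everywhere on it.

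By \eqref{cusp}, near the origin this leg satisfies $x_1\le-C^{-1}|x_2|^{3/2}$. But every descending leg satisfies $x_1\ge-Cx_2^2$, since $\beta\ge0$. So the ascending leg does not have the largest $x_1$, a contradiction.

\step{Step 3. $\nu_j<0$.}

Suppose that $\nu_j>0$ along a subsequence, and put
\[
y_j(s)=\frac{g_j}{\nu_j^2}\,u_j\Big(t_{i,j}+\frac{\nu_js}{g_j}\Big),\qquad
W_j(x)=\frac{V(\nu_j^2x/g_j)-V(o_j)}{\nu_j^2}.
\]
Then $W_j(x)\to x_2$ in $C^2_{loc}$. The loop $y_j$ has energy $1/2$ and solves \eqref{mag} with the potential $W_j$ and the parameter $\lambda_j\nu_j/g_j\to0$. Hence $y_j(s)\to(s,-s^2/2)$ in $C^1_{loc}$. Let $P$ be the parabola $x_2=-x_1^2/2$, and let $B=[-2,2]\times[-3,1]$.

Suppose that $y_j(s_j)\in B$ for infinitely many $j$. A subsequence of $y_j(s_j+\cdot)$ converges in $C^1_{loc}$ to a solution $y$ of $\ddot y=(0,-1)$ with energy $1/2$. By (J2), $y$ does not cross $P$ transversally. If its horizontal velocity $q$ were $0$, its image would be a ray $\{x_1=a,\ x_2\le1/2\}$, which does cross $P$ transversally. So $q\ne0$, and the image is
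\[
x_2=\frac{1-q^2}2-\frac{(x_1-a)^2}{2q^2}
\]
for some $a$. The intersections with $P$ are the roots of
\[
(q^2-1)x_1^2+2ax_1+q^2(1-q^2)-a^2 .
\]
The discriminant is $4q^2\big(a^2+(q^2-1)^2\big)$, so there is a simple root unless $a=0$ and $q^2=1$. Therefore $y$ runs along $P$.

It follows that, for large $j$, $B$ is a box for $y_j$, and all its strands tend to $-x_1^2/2$ in $C^1[-2,2]$. The box is outer by \eqref{outside}, so $\sigma_m=-1$. The strand through $y_j(0)$ has sign $+1$. Hence $m\ge2$ and $\sigma_{m-1}=1$. By \eqref{graph} and (o2), almost everywhere
\[
f_m''<F_j(x_1,f_m,f_m'),\qquad f_{m-1}''\ge F_j(x_1,f_{m-1},f_{m-1}'),
\]
where $F_j(x,q)\to-(1+q^2)/(1-2x_2)$ in $C^1_{loc}(\{x_2<1/2\})$. So the function $d=f_m-f_{m-1}\ge0$ satisfies
\begin{equation}\label{sturm}
d''-a_jd'-b_jd<0\quad\text{almost everywhere on }[-2,2],
\end{equation}
with continuous coefficients which converge uniformly:
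\[
a_j\to\frac{2x_1}{1+x_1^2},\qquad b_j\to-\frac2{1+x_1^2}.
\]

Let $\phi_j$ solve $\phi''=a_j\phi'+b_j\phi$ with $\phi(0)=1$ and $\phi'(0)=0$. The solution of the limit problem is $1-x_1^2$. So for large $j$ the function $\phi_j$ has zeros $x_\pm$ near $\pm1$ and is positive between them. With $\omega_j=\exp(-\int_0^{x_1}a_j)$ we get
\[
\int_{x_-}^{x_+}\omega_j\phi_j\,(d''-a_jd'-b_jd)\,dx_1=\Big[-\omega_j\,d\,\phi_j'\Big]_{x_-}^{x_+}\ge0 .
\]
This contradicts \eqref{sturm}.

\step{Step 4. The rotation of the tangent.}

By Steps 2 and 3, $\dot u_j$ has no zeros for large $j$. On $\Delta_i$, in the frame used above, $\ddot u^2_j<0$. So $\dot u_j$ passes from the upper to the lower half-plane exactly once, and it does so through the point $(\nu_j,0)$ of the negative $x_1$-axis. Hence its argument increases over $\Delta_i$ by an amount in $(0,2\pi)$. This amount tends to $\pi$, because $\dot u(t_i+\delta)=-\dot u(t_i-\delta)\neq0$.

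On the $2p$ intervals between the $\Delta_i$, the increments of the argument tend to those of $\dot u$. These cancel in pairs, since $u$ is even. So the total increment over one period tends to $2p\pi$. By (J3) it equals $2\pi$, and $p=1$.
\end{proof}

\section{Periodic Solutions with Prescribed Minimal Period}\label{results}

We can now prove the main results. We begin with superquadratic potentials, that is, with the assumption
\begin{enumerate}
\item[\textbf{(a3)}] there is $\mu>2$ such that $0<\mu V(x)\le(\nabla V(x),x)$ for all large $|x|$.
\end{enumerate}

\begin{Theorem}\label{super}
Let assumptions \textbf{\textup{(a1)}} and \textbf{\textup{(a3)}} hold. Then for every $T\in(0,T_0)$ system \eqref{sys} has a simple solution. In particular, if $V\in C^2(\bR^2,\bR)$ satisfies \eqref{rab}, then every $T>0$ is the minimal period of a solution of $\ddot u=-\nabla V(u)$.
\end{Theorem}

\begin{proof}
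By (a3), $V(x)\ge C^{-1}|x|^\mu-C$. So (a2) holds with any $A$, and we may assume that $T\in(T_-,T_+)$ with $T_\pm$ as in Section \ref{abstract}. Take $0<\lambda_j\to0$. The monotone function $c_{\lambda_j}$ is differentiable almost everywhere. By Lemma \ref{link} and Theorem \ref{exist} there are $\lambda_j$-orbits $u_j$ of periods $T_j\to T$ with
\begin{equation}\label{levels}
\alpha\le\Phi_{T_j,\lambda_j}(u_j)\le C_0T_+ .
\end{equation}

Let $\|\cdot\|$ be the norm of $L^2(0,T_j)$. Multiplying \eqref{mag} by $u_j$ and using (a3), we get the first of the inequalities
\[
\mu\int_0^{T_j}V(u_j)\,dt-C-\lambda_j\|u_j\|\|\dot u_j\|\le\|\dot u_j\|^2\le2\int_0^{T_j}V(u_j)\,dt+C+\lambda_j\|u_j\|\|\dot u_j\| .
\]
The second follows from \eqref{levels}. Since $\mu>2$ and $V(x)\ge|x|^2-C$, we obtain
\[
\|u_j\|^2+\|\dot u_j\|^2\le C+C\lambda_j\|u_j\|\|\dot u_j\| .
\]
So $(u_j)$ is bounded in $W^{1,2}$, and by \eqref{mag} also in $W^{2,2}$. A subsequence converges in $C^1_{loc}$ to a loop $u$ with $\Phi_{T,0}(u)\ge\alpha>0$. This loop is nonconstant, and it is a simple solution by Theorem \ref{limit}.

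Under \eqref{rab} we have $V(0)=0$ and $\nabla^2V(0)=0$, so $T_0=\infty$.
\end{proof}

Next we consider asymptotically linear systems, as in \cite{FR}. We assume that
\begin{enumerate}
\item[\textbf{(a4)}] $\nabla V(x)=Ax+o(|x|)$ as $|x|\to\infty$, where $A$ is symmetric and positive definite.
\end{enumerate}

\begin{Theorem}\label{asym}
Let assumptions \textbf{\textup{(a1)}} and \textbf{\textup{(a4)}} hold. Suppose that $T(A)<T<T_0$ and that $(2\pi m/T)^2\notin\spec A$ for all $m\in\bN$. Then system \eqref{sys} has a simple solution.
\end{Theorem}

\begin{proof}
Assumption (a2) holds with $(1-\ve)A$ in place of $A$, for every $\ve\in(0,1)$. As before we obtain $\lambda_j$-orbits $u_j$ satisfying \eqref{levels}, with $\lambda_j\to0$ and $T_j\to T$.

Suppose that $\|u_j\|_{C^1}\to\infty$ along a subsequence. By \eqref{mag} and (a4), a subsequence of $u_j/\|u_j\|_{C^1}$ converges in $C^1_{loc}$ to a nonzero $T$-periodic solution of $\ddot y+Ay=0$. By assumption there is no such solution. So $(u_j)$ is bounded in $C^1$, hence in $W^{2,\infty}$, and we conclude as in Theorem \ref{super}.
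\end{proof}

For almost every period no compactness assumption is needed.

\begin{Theorem}\label{almost}
Let assumptions \textbf{\textup{(a1)}} and \textbf{\textup{(a2)}} hold. Then system \eqref{sys} has a simple solution for almost every $T\in(T(A),T_0)$. In particular, if \textbf{\textup{(a1)}} holds and $V(x)/|x|^2\to\infty$ as $|x|\to\infty$, this is so for almost every $T\in(0,T_0)$.
\end{Theorem}

\begin{proof}
Fix $[T_-,T_+]\subset(T(A),T_0)$ and a sequence $\lambda_j\to0$ in $(0,\lambda_0]$. By Lemma \ref{link}, $\int_{T_-}^{T_+}|c_{\lambda_j}'|\,dT\le C_0T_+$. By Fatou's lemma, $\liminf_j|c_{\lambda_j}'(T)|<\infty$ for almost every $T$. For such a $T$, Theorem \ref{exist} gives, along a subsequence, $\lambda_j$-orbits of period $T$ with bounded energies which satisfy \eqref{levels}. They are bounded in $W^{2,\infty}$, and we conclude as in Theorem \ref{super}.
\end{proof}

\begin{Corollary}
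Let $n\ge3$ and let $V\in C^2(\bR^n,\bR)$ satisfy \eqref{rab}. Suppose that $\nabla V$ maps some two-dimensional linear subspace into itself. Then every $T>0$ is the minimal period of a solution. This applies, for instance, when $n=3$ and $V$ is invariant under the reflection in a plane through the origin.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{super} to the restriction of $V$ to the subspace.
\end{proof}

\section{Examples}\label{examples}

The first two examples illustrate the theorems. The third shows that two features of their statements are necessary.

\begin{Example}
Let $a=(1,0)$, $b=(0,2)$ and
\[
U(x)=|x|^4\,|x-a|^2\,|x-b|^2 .
\]
This potential has wells at the vertices of a scalene triangle. It is not convex, it is not monotone along rays, and no nontrivial isometry preserves it. It satisfies \eqref{rab} with any $\mu\in(2,8)$. By Theorem \ref{super}, the system $\ddot u=-\nabla U(u)$ has a simple solution of every minimal period $T>0$.
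\end{Example}

\begin{Example}
With the same $U$, put
\[
V(x)=\frac12\,(x_1^2+4x_2^2)\,\frac{U(x)}{1+U(x)} .
\]
Then (a1) and (a4) hold with $A=\operatorname{diag}(1,4)$. We have $T(A)=\pi$ and $T_0=\infty$. By Theorem \ref{asym}, every $T>\pi$ which is not a multiple of $\pi$ is a minimal period.
\end{Example}

\begin{Example}
Let $V(x)=\frac12|x|^2+\frac14|x|^4$, so that $T_0=2\pi$. A simple solution with nonzero angular momentum winds once, monotonically, around the origin. A simple solution with zero angular momentum oscillates along a line through the origin. In both cases some Cartesian coordinate $y$ of $u$ has exactly two zeros in a period and solves $\ddot y+(1+|u|^2)y=0$. By Sturm's comparison theorem $T<2\pi$. So the set of periods of simple solutions is exactly the interval $(0,T_0)$ of Theorem \ref{super}.

Now let $V(x)=\frac18x_1^2+x_2^4/(1+x_2^2)$ and $T=2\pi$. Theorem \ref{asym} applies, with $T(A)=\sqrt2\,\pi$ and $T_0=4\pi$. Every $2\pi$-periodic solution lies on the $x_2$-axis. So brake orbits cannot be omitted from the definition of a simple solution.
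\end{Example}

\end{document}
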